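\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bF}{\mathbf{F}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Hypersurfaces without stable reduction]{Canonical models and arithmetics \\
- smooth hypersurfaces without stable reduction -}
\author{Claude}
\date{Autonomous unpublished manuscript}


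\begin{abstract}
We show that the stable reduction theorem of Deligne and Mumford does not extend to
higher dimensional smooth varieties over number fields. For every prime $p$ there are smooth
hypersurfaces of general type over $\Q$ which have no stable reduction at $p$ after any finite extension.
This happens for a positive proportion of the hypersurfaces of each large degree in $\PP^{n+1}$,
for every $n\ge 3$ and suitable $p$.

We also disprove Odaka's canonical reduction conjecture on the models which minimize the modular height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

\textit{The best integral model of a variety should have stable fibers.} (*)\\
For curves this is the theorem of Deligne and Mumford \cite{DM69}.
For canonically polarized varieties of any dimension in residue characteristic zero, it is the properness of the
Koll\'ar--Shepherd-Barron--Alexeev (KSBA) moduli space (cf., \cite{Kol23a}).

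Odaka \cite{Oda18} gave $(*)$ an arithmetic meaning in all dimensions.
He extended the Faltings height to a \textit{modular height} $h_K$ of polarized arithmetic varieties,
and proved that it is minimized by the models which the Minimal Model Program predicts.
His \textit{canonical reduction conjecture} says that a minimizing model has semi-log-canonical fibers.
In the canonically polarized case, the two predictions together amount to a stable reduction theorem.

In this paper we show that $(*)$ fails for smooth hypersurfaces over $\Q$.

\begin{Def}\label{def.stable}
Let $X$ be a smooth projective variety with ample canonical class over a finite extension $K$ of $\Q_p$.
A \textit{canonical model} of $X$ is a normal flat projective $\cO_K$-scheme $\cX$ with generic fiber $X$ and special fiber
$\cX_0$, such that $K_{\cX/\cO_K}$ is $\Q$-Cartier and ample and $(\cX,\cX_0)$ is log canonical.
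It is a \textit{stable model} if moreover $\cX_0$ is semi-log-canonical.
We say that $X$ has \textit{potentially stable reduction} if it has a stable model after some finite extension of $K$.
\end{Def}

Recall that Serre's condition $S_2$ is part of the definition of semi-log-canonicity.
In residue characteristic zero every canonical model is stable. Our main result is the following.

\begin{Thm}\label{main}
Let $n\ge 3$, and let $p$ be a prime such that
$$p=3\qquad\text{or}\qquad p\le \frac{(n-1)(n-2)}{2}.$$
For every sufficiently large $e$, the forms of degree $e$ in $n+2$ variables over $\Q_p$ contain a
non-empty $p$-adically open subset whose members $F$ have the following properties.
\begin{enumerate}
\item The hypersurface $X=\{F=0\}\subset\PP^{n+1}$ is smooth with ample canonical class.
\item For every finite extension $K'$ of $\Q_p$, no canonical model of $X_{K'}$ has an $S_2$ special fiber.
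\end{enumerate}
In particular, $X$ does \textbf{not} have potentially stable reduction.
\end{Thm}

Up to scaling, such an open set contains a congruence class of integral forms.
Hence the Chinese remainder theorem gives:

\begin{Cor}\label{density}
Let $n\ge3$ and let $e$ be sufficiently large. Order the forms of degree $e$ in $\Z[T_0,\dots,T_{n+1}]$ by their
largest coefficient. A positive proportion of them define smooth hypersurfaces which have
potentially stable reduction at none of the primes of Theorem \ref{main}.
\end{Cor}

Thus the failure starts with threefolds in $\PP^4_\Q$ at the prime $3$, and no prime escapes it in high dimensions.
Theorem \ref{main} assumes neither resolution of singularities nor the Minimal Model Program.
It does not construct the canonical models. It shows that if one exists, then its special fiber contains a prescribed bad point.
In the next result the model is explicit.

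\begin{Thm}\label{main2}
There is a smooth polarized fourfold with trivial canonical bundle over a number field, with an integral
model $(\cX,\mathcal L)$ such that
\begin{enumerate}
\item $(\cX,\cX_c)$ is purely log terminal for every closed point $c$ of the base,
\item $(\cX,\mathcal L)$ with its K\"ahler--Einstein metric minimizes $h_K$ among all models over all finite extensions,
\item the fibers over $3$ are not $S_2$.
\end{enumerate}
Hence the canonical reduction conjecture of \cite[\S2.3]{Oda18} is false, and so is the ``only if'' half of the
adjunction conjecture stated there.
\end{Thm}

The closest earlier work is in equal characteristic $p$.
Koll\'ar \cite{Kol23b} discovered that flat families of stable threefolds need not have stable limits, because $S_2$ fails in the limit.
His general fibers are singular. Posva \cite{Pos} found further locally stable families with non-$S_2$ fibers among $\alpha_p$-quotients.
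Non-normal purely log terminal centers go back to \cite{CT19}, \cite{Ber19}.
In the positive direction, Arvidsson, Bernasconi and Patakfalvi \cite{ABP24} excluded this behaviour for surfaces when $p>5$.
What is new in Theorem \ref{main} is that the failure occurs for smooth varieties in characteristic zero, for the most classical
family of them, and on an open set of its parameters.

The proof has a local and a global part.
The local model is a quotient by $\Z/p$ which acts freely on the generic fiber but not on the special fiber.
Here we borrow from several sources. An automorphism of order $p$ which reduces to the identity on one factor is used by Brivio \cite{Bri23}.
The depth and the discrepancies of $\Z/p$-quotients are studied by Fogarty \cite{Fog81}, Yasuda \cite{Yas19} and Totaro \cite{Tot}, and
our quadratic bound on $p$ comes from Yasuda's numerical condition.
For the global part we attach a hypersurface of high degree to a compactification of the local model, and smooth the union.
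We then write down pluricanonical forms which extend to \textit{every} canonical model and whose ratios generate the local ring of the bad point.
This is checked one valuation at a time, with the weight function of Musta\c{t}\u{a} and Nicaise \cite{MN15} (cf., also \cite{Tem16}).

Section \ref{sec.2} proves Theorem \ref{main}. Section \ref{sec.3} proves Theorem \ref{main2} and discusses arithmetic moduli.

\subsection{Notations and Conventions}\label{Not.Cov}
\begin{enumerate}
\item In section \ref{sec.2}, $K$ is a finite extension of $\Q_p$, with ring of integers $\cO$ and uniformizer $\pi$.
We write $K',\cO',\pi'$ for a finite extension. The special fiber of an $\cO$-scheme $\cY$ is $\cY_0$.

\item Let $\bF$ be a function field of dimension $n$ over $K$. A \textit{divisorial valuation} $v$ of $\bF$ is the valuation along a component $E$ of the
special fiber of a normal flat finite type $\cO$-scheme $\cY$ with function field $\bF$. We normalize it by $v(p)=1$.
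These valuations are preserved by extension and restriction along finite field extensions.

\item Let $F(T_0,\dots,T_{n+1})$ define a smooth hypersurface. In an affine chart with coordinates $t_1,\dots,t_{n+1}$ we put
$$\Res_F=(-1)^{i-1}\frac{dt_1\wedge\dots\wedge\widehat{dt_i}\wedge\dots\wedge dt_{n+1}}{\partial_iF}.$$
The $m$-canonical forms on the hypersurface are the $G\Res_F^m$ with $G$ homogeneous of degree $m(\deg F-n-2)$.
Forms are dehomogenized without change of notation.
\end{enumerate}

\section{Weights of pluricanonical forms}\label{sec.2}

\subsection{General preparations on weights}

Let $v$, $E$ and $\cY$ be as in \ref{Not.Cov}(2). Let $\theta_E$ generate $\omega_{\cY/\cO}$ at the generic point of $E$, and let $t_E$ be a uniformizer there.

\begin{Def}[cf., \cite{MN15}]
The \textit{weight} of a rational $m$-canonical form $\eta$ is
$$\wt_v(\eta)=v(\eta/\theta_E^m)+m\bigl(v(t_E)-v(\pi)\bigr).$$
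A rational pluricanonical form on a geometrically integral variety $X$ over $K$ is \textit{integral} if, for every finite extension $K'$,
its weight on $X_{K'}$ over $K'$ is non-negative at every divisorial valuation.
\end{Def}

If $\cX$ is a normal model and $\eta$ generates $mK_{\cX/\cO}$ at the center of $v$, then
$\wt_v(\eta)$ is $m\,v(t_E)$ times the log discrepancy of $E$ with respect to $(\cX,\cX_0)$.

\begin{Lem}\label{weights}
\begin{enumerate}
\item Let $v'$ extend $v$ to a finite extension $\bF'$ of $\bF$. There is $\delta\ge0$ such that $\wt_{v'}(\eta)=\wt_v(\eta)+m\delta$ for all $m$-canonical forms $\eta$ of $\bF$,
and $\delta=0$ if $v'$ is tamely ramified over $v$. Weights are also unchanged by tame extensions of the ground field $K$.

\item Suppose that $\bF'/\bF$ is cyclic of degree $p$ with generator $\sigma$, and that $\delta>0$. Then $v'$ is $\sigma$-invariant and
$$v'(\sigma f-f)\ge v'(f)+\frac{\delta}{p-1}\qquad(f\in\bF').$$

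\item For $f_1,\dots,f_n\in\bF$ we have $\wt_v(df_1\wedge\dots\wedge df_n)\ge\sum v(f_i)$.

\item Let $t=(t_1,\dots,t_n)$ be a transcendence basis of $\bF$. Put $dt=dt_1\wedge\dots\wedge dt_n$ and $\lambda_t=\max\{0,-v(t_1),\dots,-v(t_n)\}$.
Let $H$ be a form of degree $N$ in $n+1$ variables over $\cO$, whose reduction is non-zero and has multiplicity at most $\mu\ge 1$ at every point of $\PP^n$. Then
$$0\le v(H(1,t))+N\lambda_t\le\mu\bigl(\wt_v(dt)+(n+1)\lambda_t\bigr).$$
\end{enumerate}
\end{Lem}

\begin{proof}
(1) We have $\delta=v'(\mathfrak d)+v'(t_{E'})-v(t_E)$, where $\mathfrak d$ is the different. This is non-negative, and it vanishes in the tame case.
Replacing the ground field $K$ by $K'$ changes weights by the same expression for $K'/K$.

(2) Since $\delta>0$, the valuation $v$ does not split. So the valuation ring of $v'$ is generated over that of $v$ by one element $a$.
Either $a$ is a uniformizer and the ramification index is $p$, or $a$ is a unit whose residue has degree $p$.
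Put $\kappa=v'(\sigma a/a-1)$. The different is $\prod_{0<i<p}(\sigma^ia-a)$, and its factors all have the same value.
In both cases this gives $\delta=(p-1)\kappa$. In both cases we also have
$v'(\sum_{i<p} c_ia^i)=\min v'(c_ia^i)$ for $c_i\in\bF$, and $v'(\sigma a^i-a^i)\ge v'(a^i)+\kappa$. The claim follows.

(3) We may assume that the $f_i$ are algebraically independent, and by (1) that $\bF=K(f_1,\dots,f_n)$.
The claim then says that $\PP^n_\cO$ with its special fiber and its coordinate hyperplanes is log canonical. This is a simple normal crossing pair.

(4) Again we may assume $\bF=K(t)$. The middle term is the value $v(D)$ of the divisor $D=\{H=0\}\subset\PP^n_\cO$. The bracket on the right is the weight $A$ of a local
generator of $\omega_{\PP^n/\cO}$. Let $\cO'=\cO[\pi^{1/l}]$ with $l$ prime to $p$.
On the regular scheme $\PP^n_{\cO'}$ the divisor $D/\mu$ has multiplicity at most one, so $(\PP^n_{\cO'},D/\mu)$ is log canonical.
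(Blow up the successive centers of a valuation. The multiplicity of the strict transform stays at most one, and the exceptional divisors get non-positive coefficients.)
By (1) this gives $v(D)\le\mu(A+v(\pi)/l)$. Let $l\to\infty$.
\end{proof}

The next lemma is the source of all our bad points.

\begin{Lem}\label{notS2}
Let $\langle\sigma\rangle=\Z/p$ act on a smooth affine $\cO$-scheme $\cZ$, with quotient $\cU$.
Suppose that the fixed locus in $\cZ_0$ has codimension at least two, and let $z$ be a closed point of it.
Suppose that $\sigma w-w=c\,\epsilon$ for some regular functions $w,\epsilon$ with $\epsilon(z)\ne0$ and some $0\ne c\in\pi\cO$.
Then $\cU_0$ is not $S_2$ at the image of $z$.
\end{Lem}

\begin{proof}
Otherwise we may shrink $\cU$ so that $\cU_0$ is $S_2$. Then $\cO_\cU/c$ is $S_2$, being an iterated extension of $\cO_{\cU_0}$.
The class of $w$ modulo $c$ is invariant. It descends over the free locus, where $\cZ\to\cU$ is an \'etale torsor, and then extends to a section of $\cO_\cU/c$.
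So $w+cg$ is invariant for some regular function $g$ on $\cZ$. This means $\epsilon+\sigma g-g=0$, which is false at $z$.
\end{proof}

\subsection{The local models}\label{local}

From now on in this section, $n$ and $p$ are as in Theorem \ref{main}, $\zeta$ is a primitive $p$-th root of unity, $K=\Q_p(\zeta)$ and $\pi=\zeta-1$.

For $1\le d\le p-1$, take variables $y_0,\dots,y_d,w$ and put
$$u=w^p,\qquad x_k=\sum_{j=0}^d y_j(\zeta^kw)^j\quad(k\in\Z/p).$$
Let $\sigma$ fix the $y_j$ and send $w$ to $\zeta w$, so that $\sigma x_k=x_{k+1}$.
Since $\prod_{j=0}^d(\sigma-\zeta^j)$ kills $x_0$, each $x_k$ is an $\cO$-linear combination of $x_0,\dots,x_d$. So $\sigma$ acts on
$$A_d=\cO[x_0,\dots,x_d,w^{\pm1}],\qquad A_d[1/p]=K[y_0,\dots,y_d,w^{\pm1}].$$
The elements $z_i=(\sigma-1)^ix_0$ $(0\le i\le d)$ form another basis of the span of the $x_k$.
Modulo $\pi$, $\sigma$ fixes $w$ and $z_d$, and its fixed locus is $z_1=\dots=z_d=0$.

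We define an affine $\cO$-scheme $\cZ$ as follows. In each case $r$ is a possibly empty list of further $\sigma$-invariant variables, which brings the relative dimension up to $n$.
\begin{enumerate}
\item[(a)] If $p\ge5$, let $d$ be the least positive integer with $d(d+1)\ge2p$. Then $2\le d\le p-1$ and $d+2\le n$. Put $\cZ=\Spec A_d[r]$.

\item[(b)] If $p=3$, let $\cZ\subset\Spec A_2[r]$ be given by
$$x_0x_1x_2=y_0^3+uy_1^3+u^2y_2^3-3uy_0y_1y_2=1+g.$$

\item[(c)] If $p=2$, take a second set of variables $x'_0=y_0'+y_1'w$, $x_1'=y_0'-y_1'w$. Let $\cZ\subset\Spec A_1[x_0',x_1',r]$ be given by
$$x_0x_1=y_0^2-uy_1^2=1+g.$$
\end{enumerate}
In (b) and (c), $g$ is a general polynomial over $\Q_p$ in the $n+1$ invariant variables $u,y,y',r$, of degree $5$ and $3$ respectively.
We take its coefficients so small that $g$ is divisible by $p^3$ in the ambient ring.
The equation then defines a smooth projective hypersurface
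$$X_1=\{F_1=0\}\subset\PP^{n+1}_{\Q_p},\qquad u=T_1/T_0.$$
In (a) we let $X_1$ be a hyperplane of $\PP^{n+1}_{\Q_p}$ with affine coordinates $u=T_1/T_0,y,r$.

In all cases the generic fiber of $\cZ$ is the \'etale cover $w^p=u$ of $U_K$, where $U=X_1\cap\{T_0T_1\ne0\}$.
The special fiber $\cZ_0$ is a product of a torus and an affine space. Thus $\cZ$ is smooth over $\cO$.
The fixed locus in $\cZ_0$ has codimension $d$ in (a), and codimension two in (b) and (c). It contains an $\mathbb F_p$-point $z$.
We put
$$\cU=\cZ/\langle\sigma\rangle,\qquad o=\text{the image of }z,\qquad R=\text{the henselization of }\cO_{\cU,o}.$$
Quotients commute with flat base change, so $\cU_{\cO'}$ is normal with reduced special fiber for every $\cO'$.
Since $\sigma w-w=\pi w$, Lemma \ref{notS2} shows that
\begin{equation}\label{bad}
\cU_0\text{ is not }S_2\text{ at }o.
\end{equation}

The form $dx\wedge dr\wedge dw/w$ in (a), and the residue of the corresponding ambient form in (b) and (c), generates $\omega_{\cZ/\cO}$ and is an eigenvector of $\sigma$.
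Multiplying by a power of $w$, we get an invariant generator $\theta$. The quotient map is \'etale in codimension one, so $\theta$ also generates $\omega_{\cU/\cO}$.

Next we fix a compactification over $\Z_p$.
The group $\mathrm{Gal}(K/\Q_p)$ acts on $\cZ$, fixing $w,y,y',r$. With $\sigma$ it generates the affine group of $\Z/p$, which permutes the $x_k$.
Let $B\subset\cO(\cZ)$ be the ring of invariants of this group, so that $B[1/p]=\cO(U)$.
The $x_k$ are distinct on $\cZ_0$, so the group acts faithfully on $\cZ_0$. Hence
\begin{equation}\label{sep}
\cZ_0\to(\Spec B/p)_{\rm red}\text{ is generically \'etale.}
\end{equation}
Choose forms $s_0=(T_0T_1)^a,s_1,\dots,s_l$ over $\Q_p$ which span the forms of degree $2a$ and satisfy $B=\Z_p[s_1/s_0,\dots,s_l/s_0]$.
Let $\cY\subset\PP^l_{\Z_p}$ be the closure of the image of $X_1$. Its open subset $\{s_0\ne0\}$ is $\Spec B$.

Let $K'/K$ be finite, let $v$ be a divisorial valuation of $K'(X_1)$, and let $v'$ extend it to the function field of $\cZ_{K'}$. We also write $v(f)$ for $v'(f)$. Put
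$$\lambda=\lambda(v)=\max_j\bigl(-v(s_j/s_0)\bigr)\ge0.$$
We write $\alpha\gtrsim\beta$ if $\alpha\ge\beta-C\lambda$ for a constant $C$ which is independent of $K'$ and $v'$.
Every $f\in\cO(\cZ)$ is integral over $B$, so $v(f)\gtrsim0$.

\begin{Prop}\label{estimates}
\begin{enumerate}
\item We have $\wt_{v'}(\theta)\gtrsim0$. If $f\in\cO(\cZ)$ is not divisible by $\pi$, then $\mu\wt_{v'}(\theta)\gtrsim v(f)$ for some positive integer $\mu=\mu(f)$.
\item We have $p\cdot\wt_v(\theta)\gtrsim\wt_{v'}(\theta)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Since $\cZ$ is smooth and affine, $\theta$ is a finite sum $\sum b_t\,dt$. Here $b_t\in\cO(\cZ)$ and $t$ runs over transcendence bases contained in $\cO(\cZ)$.
For each $v'$, one of these finitely many $t$ satisfies $\wt_{v'}(\theta)\gtrsim\wt_{v'}(dt)$. Lemma \ref{weights}(3) gives the first claim.

For each $t$, the constant term of an algebraic equation of $f$ over $K[t]$ gives a primitive polynomial $H_t\in\cO[t]$ with $H_t/f\in\cO(\cZ)[1/p]$.
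As $\pi\cO(\cZ)$ is a prime ideal not containing $f$, we have $H_t/f\in\cO(\cZ)$. Thus $v(H_t)\gtrsim v(f)$.
Now apply Lemma \ref{weights}(4) with any $\mu$ exceeding all the degrees of the $H_t$, and note that $0\gtrsim\lambda_t$.

(2) Write $\wt_{v'}(\theta)=\wt_v(\theta)+(p-1)\kappa$. It is enough to show
\begin{equation}\label{goal}
\wt_{v'}(\theta)\gtrsim p\kappa.
\end{equation}
By (1) we may assume $\kappa>0$. Then Lemma \ref{weights}(2) says that $\sigma-1$ raises values by at least $\kappa$.
Applied to $w$, this gives $\kappa\le1/(p-1)$. So for any fixed $\lambda_0>0$, \eqref{goal} follows from (1) when $\lambda\ge\lambda_0$.
We may therefore assume that $\lambda$ is small.

In case (a) we have $v(z_i)\ge v(z_0)+i\kappa\gtrsim i\kappa$. Lemma \ref{weights}(3) gives
$\wt_{v'}(\theta)\gtrsim\frac{d(d+1)}2\kappa\ge p\kappa$.

In cases (b) and (c) we have $v(g)\ge2$, since $\lambda$ is small. Let $\Phi=\prod x_k-1-g$ be the equation of $\cZ$, and $\Phi'=\partial\Phi/\partial x_{p-1}$.
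Then $x_{p-1}\Phi'\in1+p^3\cO(\cZ)$ has value zero, so $v(1/\Phi')\gtrsim0$.

In case (b), $\theta$ is $dx_0\wedge dx_1\wedge dr\wedge dw/\Phi'$ up to sign and a power of $w$.
Let $\alpha$ be an element of largest value among the $x_1-\zeta^i$, and put $\beta=x_1-x_0=\alpha-\sigma^{-1}\alpha$.
Then $v(\beta)\ge v(\alpha)+\kappa\gtrsim\kappa$. The identity
$$x_1^3-x_0x_1x_2=x_1\,\beta\,\sigma\beta-x_1^2(\sigma\beta-\beta)$$
gives
$$3v(\alpha)\ge v(x_1^3-1)\gtrsim\min\{2,\,v(\beta)+\kappa\}\ge\min\{2,\,v(\alpha)+2\kappa\}.$$
As $\kappa\le1/2$, we get $v(\alpha)\gtrsim\kappa$, and hence $v(\beta)\gtrsim2\kappa$.
Since $dx_0\wedge dx_1=\pm d\alpha\wedge d\beta$, Lemma \ref{weights}(3) gives \eqref{goal}.

In case (c), $\theta$ is $dx_0\wedge dx_0'\wedge dx_1'\wedge dr\wedge dw/\Phi'$ up to sign and a power of $w$.
Let $\alpha$ be an element of larger value among $x_0\pm1$. From $x_0^2-x_0x_1=-x_0(\sigma\alpha-\alpha)$ we get
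$2v(\alpha)\ge v(x_0^2-1)\gtrsim\min\{2,v(\alpha)+\kappa\}$. As $\kappa\le1$, this gives $v(\alpha)\gtrsim\kappa$.
Also $v(x_1'-x_0')\gtrsim\kappa$, and \eqref{goal} follows as before.
\end{proof}

\subsection{Anchors}

The following notion records that the germ $(\cU,o)$ is seen by integral forms on a hypersurface.
Points are written in the chart $T_0=1$.

\begin{Def}\label{anchor}
Let $F$ and $h$ be forms over $\Q_p$, with $X=\{F=0\}\subset\PP^{n+1}$ smooth. An \textit{anchor} for $(F,h)$ consists of
a point $P\in R[1/p]^{n+1}$ with $F(P)=0$ and $h(P)\in R[1/p]^\times$, an integer $m\ge2$, and forms $G_0,\dots,G_q$ over $K$ of degree
$m(\deg F-n-2)+\deg h$, such that
\begin{enumerate}
\item[(A1)] the rational forms $\eta_j=(G_j/h)\Res_F^m$ on $X_K$ are integral,
\item[(A2)] $P^*\eta_0\in R^\times\theta^m$,
\item[(A3)] the ratios $G_j(P)/G_0(P)$ $(1\le j\le q)$ lie in $R$ and generate its maximal ideal.
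\end{enumerate}
\end{Def}

Note that (A2) implies that $G_0(P)\in R[1/p]^\times$, and that $P$ embeds $K(X)$ in the fraction field of $R$.

\begin{Prop}\label{obstruction}
Suppose that $(F,1)$ has an anchor. Then no canonical model of $X$ over a finite extension $K'$ of $\Q_p$ has an $S_2$ special fiber.
\end{Prop}

\begin{proof}
Let $\cX$ be a canonical model over $\cO'$. Its special fiber is reduced, and the residue field is perfect, so $\cX$ remains normal after base change.
By Lemma \ref{weights}(1) it remains a canonical model over the tame extension $K'(\zeta)$. So we may assume $K\subset K'$.

We have $\cX=\Proj S$ with $S_i=H^0(\cX,imK_{\cX/\cO'})$. Condition (A1), applied to the components of $\cX_0$, gives $\eta_j\in S_1$.
Conversely, every $\xi\in S_i$ has non-negative weight at every divisorial valuation over $K'$, because $(\cX,\cX_0)$ is log canonical.

The ring $R'=R\otimes_\cO\cO'$ is the henselization of $\cU_{\cO'}$ at the rational point $o$. It is normal, and the function $P^*(\xi/\eta_0^i)$ lies in $R'[1/p]$.
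At a minimal prime of $\pi'R'$, the form $P^*\eta_0$ has weight zero by (A2), and $P^*\xi$ has non-negative weight by Lemma \ref{weights}(1).
Hence $P^*(\xi/\eta_0^i)\in R'$. This defines a morphism
$$\Spec R'\longrightarrow\Spec S_{(\eta_0)}\subset\cX.$$
Let $o'$ be the image of the closed point. Both $R'$ and $\cO_{\cX,o'}$ have the residue field of $\cO'$.
By (A3), the maximal ideal of $\cO_{\cX,o'}$ generates that of $R'$. So $\widehat\cO_{\cX,o'}\to\widehat{R'}$ is surjective.
Both rings are completions of excellent normal local rings of dimension $n+1$, hence domains of the same dimension.
So the map is an isomorphism of $\cO'$-algebras, and \eqref{bad} shows that $\cX_0$ is not $S_2$ at $o'$.
\end{proof}

We first find an anchor on $X_1$, by allowing poles along a divisor of high degree.

\begin{Prop}\label{first}
There is a non-constant form $h$ over $\Q_p$ such that $\{h=0\}$ is smooth and transversal to $X_1$, and $(F_1,h)$ has an anchor.
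\end{Prop}

\begin{proof}
We begin with a projection. We claim that there are forms $\rho_0,\dots,\rho_n$ over $\Z_p$ in $s_0,\dots,s_l$, of some common degree $b$ and without common zero on $\cY$,
such that the finite morphism $\rho\colon\cY\to\PP^n_{\Z_p}$ is generically \'etale on $Y=(\Spec B/p)_{\rm red}$.

To see this, fix a smooth closed point $y$ of $Y$. Forms of large degree take arbitrary values on a given finite subscheme.
So we can choose successively forms $\rho_i$ over $\mathbb F_p$, of degrees $b_i$ prime to $p$, such that $\rho_i$ vanishes neither at $y$ nor on any component of
$\cY_0\cap\{\rho_0=\dots=\rho_{i-1}=0\}$. We can also require that the differential of $\rho_i/s_0^{b_i}$ on $Y$ at $y$ is zero for $i=0$, and that these differentials are
independent for $1\le i\le n$. Raise the $\rho_i$ to powers prime to $p$ to make the degrees equal, and lift them to $\Z_p$. This proves the claim.
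After a linear change we may assume that $o$ maps to $(1:0:\dots:0)$.

Put $\tau_i=\rho_i/s_0^b\in B$ and $t_i=\tau_i/\tau_0$. Since the $\rho_i$ have no common zero, $\min_iv(\tau_i)=-b\lambda$, and so $\lambda_t=v(\tau_0)+b\lambda$.
Write $\tau_0^{n+1}dt=J\theta$ with $J\in\cO(\cZ)$. By \eqref{sep}, $J$ is not divisible by $\pi$.
So Proposition \ref{estimates} gives an integer $m\ge2$ with
\begin{equation}\label{J}
(m-1)\wt_v(\theta)\gtrsim v(J).
\end{equation}

Let $N$ be prime to $p$, and let $H$ be a general form of degree $N$ over $\Z_p$ which is congruent modulo $p$ to the Fermat form.
Its reduction is smooth, and $H(\tau)$ is a unit at $o$. Lemma \ref{weights}(4) with $\mu=1$ reads
\begin{equation}\label{H}
v(H(\tau))+Nb\lambda\le\wt_v(\theta)+v(J)+(n+1)b\lambda.
\end{equation}
Let $f_0=1$, let $f_1,\dots,f_q\in\cO(\cU)$ generate the ideal of $o$, and put $\eta_j=f_j\theta^m/H(\tau)$.
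By \eqref{J} and \eqref{H},
$$\wt_v(\eta_j)\ge(Nb-C)\lambda,$$
where $C$ depends on none of $N,H,K',v$. So the $\eta_j$ are integral when $N$ is large.

By Bertini's theorem in characteristic zero, $H(\rho)$ cuts out a smooth divisor on $X_1$. Add a general multiple of $F_1$ to $H(\rho)$, and call the result $h$.
Then $\{h=0\}$ is smooth and transversal to $X_1$, and $H(\tau)=h/s_0^{bN}$ on $X_1$.
The forms $f_j\theta^m$ are regular on $U_K$. So for $N$ large we have $s_0^{bN}f_j\theta^m=G_j\Res_{F_1}^m$ with forms $G_j$ over $K$.
Together with the tautological point $P$, these give an anchor.
\end{proof}

\subsection{Smoothing}

Now we remove the poles.

\begin{Prop}\label{smoothing}
Let $F_1$ and $h$ be any non-constant forms over $\Q_p$ defining smooth transversal hypersurfaces, and suppose that $(F_1,h)$ has an anchor.
If $F$ is sufficiently close to $F_1h$ and defines a smooth hypersurface $X$, then $(F,1)$ has an anchor.
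\end{Prop}

\begin{proof}
Let $(P,m,G_j)$ be the given anchor, with forms $\eta_j$. After scaling, $F_1$ and $h$ have coefficients in $\Z_p$.
Suppose $F\equiv F_1h$ modulo $p^{6M}$ with $M$ large. In this proof $C$ denotes constants which are independent of $M,F,K'$ and $v$.
We use the forms $G_jh^{m-1}$, which have the right degree, and put
$$\eta_j'=G_jh^{m-1}\Res_F^m.$$

\textit{Step 1: a uniform bound for $\Res_F$.}
Let $v$ be a divisorial valuation of $K'(X)$. Work in an affine chart whose coordinates $t=(t_1,\dots,t_{n+1})$ have non-negative values.
We claim
\begin{equation}\label{crude}
\wt_v(\Res_F)\ge-C.
\end{equation}
The Hessian of $F_1h$ has rank two at each singular point of $\{F_1h=0\}$. So $F_1h$, its first derivatives and the $2\times2$ minors of its Hessian generate the unit ideal over $\Q_p$.
Hence, for $M$ large, some $\partial_iF$ or some $2\times2$ minor of the Hessian of $F$ has value at most $C$.
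In the first case \eqref{crude} follows from Lemma \ref{weights}(3).

In the second case, choose $i$ with $v(\partial_iF)$ minimal. There are $j,k$ with
$$v(\partial_iF\cdot\partial_j\partial_kF-\partial_jF\cdot\partial_i\partial_kF)\le v(\partial_iF)+C,$$
since otherwise the Hessian would have rank at most one modulo elements of value greater than $C$.
Let $D$ denote the expression in the bracket on the left. On $X$ we have
$$d(\partial_kF)\wedge\bigwedge_{\nu\ne i,j}dt_\nu=\pm D\Res_F.$$
By Lemma \ref{weights}(3), the left side has weight at least $v(\partial_kF)\ge v(\partial_iF)$. This proves \eqref{crude}.

\textit{Step 2: condition (A1).}
If $v(h)>2M$, then \eqref{crude} gives $\wt_v(\eta_j')\ge2M(m-1)-C\ge0$. If $v(G_j)\ge3M$, it gives $\wt_v(\eta_j')\ge0$ in the same way.
So suppose that $v(h)\le2M$ and $v(G_j)<3M$. Then $v(F_1)\ge4M$.
Since $\{F_1=0\}$ is smooth, $v(\partial_iF_1)\le C$ for some $i$. It follows that
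$$v(\partial_iF)=v(h)+v(\partial_iF_1).$$
By Hensel's lemma, $F_1$ has a zero $t^*$ in the henselization of $(K'(X),v)$ which differs from $t$ only in the $i$-th coordinate, with $v(t_i^*-t_i)\ge4M-C$.
Each of $h$, $G_j$ and $\partial_iF_1$ has the same value at $t^*$ as at $t$.
The other $n$ coordinates form a transcendence basis, so $t^*$ embeds the function field of $\{F_1=0\}$ in the henselization.
Let $\omega$ be the wedge product of their differentials. Up to sign,
$$\eta_j'=\frac{G_j(t)\,h(t)^{m-1}}{\partial_iF(t)^m}\,\omega^m,\qquad
\eta_j=\frac{G_j(t^*)}{h(t^*)\,\partial_iF_1(t^*)^m}\,\omega^m.$$
The two coefficients have the same value. So $\wt_v(\eta_j')$ equals the weight of $\eta_j$ computed in the henselization.
This is non-negative by (A1) and Lemma \ref{weights}(1).

\textit{Step 3: conditions (A2) and (A3).}
Since $h(P)$ is invertible and $\{F_1=0\}$ is smooth, there is $\xi\in R[1/p]^{n+1}$ with $\sum\xi_i\,\partial_i(F_1h)(P)=1$.
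For $M$ large, $p^{-3M}F(P+p^{3M}T\xi)$ is a polynomial in $T$ over $R$ which is congruent to $T$ modulo $p$.
It has a root in the henselian ring $R$. So $F$ has a zero $P'$ with $P'-P\in p^{3M-C}R^{n+1}$. We have
$$P'^*\Res_F=\frac{\sum_i(-1)^{i-1}\xi_i\,dP'_1\wedge\dots\wedge\widehat{dP_i'}\wedge\dots\wedge dP'_{n+1}}{\sum_i\xi_i\,\partial_iF(P')},$$
and the same formula with $P$ and $F_1h$ in place of $P'$ and $F$ gives $P^*\Res_{F_1}/h(P)$.
A wedge product of $n$ differentials of elements of $R$ lies in $R\theta$. Therefore
$$P'^*\eta'_j-P^*\eta_j\in p^{3M-C}R\,\theta^m\subset p^2R\,\theta^m.$$
So (A2) holds for $P'$, and (A3) holds by Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{first} and \ref{smoothing}, in some degree $e_0$ there is a non-empty open set of smooth forms $F$ such that $(F,1)$ has an anchor.
Suppose this holds in degree $e$. Take such an $F$, with anchor $(P,m,G_j)$, and a general linear form $h$ close to $T_0$.
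Then $\{h=0\}$ is transversal to $\{F=0\}$ and $h(P)\in1+pR$. So $(P,m,G_jh)$ is an anchor for $(F,h)$, and Proposition \ref{smoothing} gives such an open set in degree $e+1$.
Hence there is one in every degree $e\ge e_0$. The canonical class is ample for $e>n+2$, and Proposition \ref{obstruction} completes the proof.
\end{proof}

\section{Further discussions}\label{sec.3}

\subsection{Failure of canonical reduction}

We use the Calabi--Yau case of Odaka's minimization theorem \cite[\S2.3]{Oda18}.
Let $(\cX,\mathcal L)$ be a log terminal polarized arithmetic variety whose canonical class is relatively numerically trivial, and suppose that
$(\cX,\cX_c)$ is log canonical for every closed point $c$ of the base. The theorem says that $(\cX,\mathcal L)$, with its K\"ahler--Einstein metric, minimizes $h_K$ among
the metrized models of its generic fiber.

\begin{proof}[Proof of Theorem \ref{main2}]
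Take a number field over which the elliptic curve $y^2=x^3+1$ has good reduction everywhere and has a rational point $Q$ of order three.
Let $\mathcal E$ be its smooth model. On $\cZ=\mathcal E^4$ put
$$\sigma(a_0,a_1,a_2,b)=(a_1,a_2,a_0,b+Q).$$
Let $\cX=\cZ/\langle\sigma\rangle$, with any ample line bundle $\mathcal L$. This construction commutes with finite extensions of the number field.

Away from $3$ the action is free, so $\cX$ is smooth there.
At a prime over $3$ the curve is supersingular, so $Q$ reduces to the origin. The fixed locus in that fiber is $a_0=a_1=a_2$, of codimension two.
A generator $\theta$ of the translation invariant $4$-forms, chosen locally on the base, is $\sigma$-invariant. So it generates $\omega_\cX$.

Let $v$ be a divisorial valuation over $3$, let $v'$ extend it to $\cZ$, and write $\wt_{v'}(\theta)=\wt_v(\theta)+2\kappa$.
If $\kappa>0$, the center of $v'$ lies in the fixed locus. Take an \'etale coordinate $t$ on $\mathcal E$ near the common image of this center in the first three factors, and put $x_0=t(a_0)$.
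Then $x_0$, $(\sigma-1)x_0$ and $(\sigma-1)^2x_0$ are part of a system of \'etale coordinates. Lemma \ref{weights}(2),(3) give $\wt_{v'}(\theta)\ge\kappa+2\kappa$.
So in every case
$$\wt_v(\theta)\ge\tfrac13\wt_{v'}(\theta).$$
The right side is positive unless $v'$ is the valuation along the special fiber, because $\cZ$ is smooth.
This proves (1), and shows that $\cX$ is log terminal. Odaka's theorem, applied over each finite extension, gives (2).

For (3), work over the completion at a prime over $3$. Let $w$ be a local parameter along the zero section of the last factor, and put $c=w(Q)$. Then $c$ is a non-zero non-unit.
The formal group law shows that $\sigma w-w$ is $c$ times a unit at the origin of $\cZ_0$. So Lemma \ref{notS2} applies to an invariant affine neighborhood of the origin.
\end{proof}

\subsection{Arithmetic moduli}

Theorem \ref{main} says that the valuative criterion of properness fails along smooth hypersurfaces of characteristic zero.

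\begin{Cor}
Let $n,p,e$ be as in Theorem \ref{main}. Let $\mathcal M$ be an algebraic stack over $\Z_p$ with a family of varieties, such that
\begin{enumerate}
\item every smooth hypersurface of degree $e$ in $\PP^{n+1}_{\overline{\Q}_p}$ occurs in the family,
\item over the ring of integers of a finite extension of $\Q_p$, every member whose generic fiber is such a hypersurface is a stable model.
\end{enumerate}
Then $\mathcal M$ is not proper over $\Z_p$.
\end{Cor}

So a projective Arakelov K-moduli space, as proposed in \cite[\S3.3]{Oda18}, cannot be a moduli space of stable models. If it carries the canonical
models, it has to allow fibers which are not $S_2$. We end with the limits of what has been proved.

\begin{Rem}
Definition \ref{def.stable} imposes log canonicity on the pair $(\cX,\cX_0)$, as in the usual notion of a locally stable family.
One may instead ask only that $K_{\cX/\cO}$ be $\Q$-Cartier and ample and that $\cX_0$ be semi-log-canonical.
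The two definitions of a stable model agree if the ``if'' half of the adjunction conjecture of \cite{Oda18} holds. We neither prove nor use that half.
\end{Rem}

\begin{Rem}
Our bad points have codimension at least two in the special fiber. So our results do not contradict the arithmetic Minimal Model Program,
and we make no claim against the arithmetic Yau--Tian--Donaldson conjecture.
We also do not treat surfaces, nor decide whether the range of primes in Theorem \ref{main} is optimal.
\end{Rem}

\end{document}
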